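# Dynamical TAP equations for spherical spin glasses: all initial conditions and the optimal error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dynamical Thouless–Anderson–Palmer (TAP) equations for the Langevin dynamics of mixed spherical $p$-spin models, at any temperature and at fixed couplings. Outside an exponentially unlikely set of couplings, they hold simultaneously for all initial configurations and all bounded time-dependent fields, including those chosen as functions of the couplings. Up to time $T$ the error is at most $e^{c(1+T)}N^{-1/2}$. For fixed $T$ and large $N$, the closed equations have a unique solution. It gives the magnetisations, the energy, the correlation and the response with error of order $N^{-1/2}$. This order is optimal whenever a cubic interaction is present.

---

The dynamics of a mean field glass is usually studied after averaging over the couplings. This gives closed equations for the correlation and response functions [1], but it removes the landscape in which a given sample moves. In statics the landscape is retained by the TAP equations [2], which determine the local magnetisations at fixed couplings.

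Biroli [3] proposed their dynamical counterpart for the spherical $p$-spin model. The magnetisations feel the mean field force and a reaction term with memory. His derivation is a Plefka expansion in superspace, stopped at second order by counting powers of $N$. Later derivations for other models [4] are also formal.

According to [3], the starting configuration may be correlated with the couplings. This is the case that matters for the landscape, since one wants to start at a minimum, at a saddle or inside a state. It is also the case in which power counting is hardest to justify, because all $N$ coordinates of the starting point can be adapted to the couplings.

The rigorous results cover particular initial conditions. Ben Arous, Dembo and Guionnet [5] proved the equations of [1] for initial data independent of the couplings. Dembo and Subag obtained closed scalar equations for a start on a band around a critical point [6]. They also treated a Gibbs start in the replica symmetric phase and in generic strictly one-step phases [7]. Recent quantitative results [8] concern two-body interactions and independent initial data. For an arbitrary starting point, the available results are inequalities for one-time quantities [9].

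In this article we give what is, to our knowledge, the first proof of the dynamical TAP equations of this model. The equations are those of [3], written for a general mixture. We establish three things.

1. They hold on a single event of probability $1-e^{-AN}$, for every starting point on the sphere and every bounded field.
2. Their error is of order $N^{-1/2}$, with no logarithmic factor. In the original spin variables, the equation for the $N$ magnetisations has terms of Euclidean norm $O(\sqrt N)$ and a residual of norm $O(1)$.
3. This order cannot be improved in general.

We write each residual as a Gaussian divergence and bound its tails by Stein's method, in the form of [10]. Chatterjee [11] used Stein's method for the static TAP equations. Subag [12] used many replicas to obtain static statements that are uniform over the sphere. The new ingredient here is that thermal averaging makes the vector field under the divergence of order $1/N$ in the supremum norm, and this is exactly the norm to which the dynamics is sensitive.

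Section I contains the Gaussian inequality behind the method. Section II applies it to the dynamics. Section III studies the solution of the closed equations and the size of the error. Section IV concludes, and two comparison arguments are given in the appendices.

## I. Static estimates

### A. The model

We write the spins as $\sqrt N x_i$, with $x$ on the unit sphere of $\mathbb R^N$, $N\ge2$. Fix $\xi(q)=\sum_{p=2}^P\gamma_p^2q^p$ and let

$$
H(x)=\frac1{\sqrt N}\sum_{p=2}^P\gamma_p\sum_{i_1,\dots,i_p=1}^N g_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},
$$

with independent standard Gaussian couplings. The Boltzmann weight is $e^{NH}$, so the temperature is included in $\xi$. The model of [3] has $\xi(q)=\beta^2q^p/2$. As in [5–7], and unlike [3], we keep the couplings with repeated indices.

Let $\mathcal H$ be the span of the monomials whose degree $p$ has $\gamma_p\neq0$. Put $e_\alpha(x)=\gamma_p\binom p\alpha^{1/2}x^\alpha$, and let $(\cdot,\cdot)$ be the scalar product in which these polynomials are orthonormal. Then

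$$
H=N^{-1/2}\sum_\alpha g_\alpha e_\alpha,\qquad \sum_\alpha e_\alpha(x)e_\alpha(y)=\xi(x\cdot y), \tag{1}
$$

with independent standard Gaussians $g_\alpha$.

We also use the norm $\|f\|=\sup_{|x|\le1}|f(x)|$. Separating homogeneous parts and polarising gives, for the norms of the derivatives as multilinear maps,

$$
\|D^jf(x)\|\le c\,\|f\|(1+|x|)^P. \tag{2}
$$

Fix $A\ge1$. There is $L=L(\xi,A)\ge1$ such that

$$
\mathbb P(\|H\|>L)\le\tfrac12e^{-AN}. \tag{3}
$$

Indeed, the norm of the $p$-linear form with coefficients $g_{i_1\dots i_p}$ is at most twice its maximum over a product of $1/(2p)$-nets of the sphere. This is a maximum of $e^{cN}$ standard Gaussians.

### B. Reaction terms as Gaussian divergences

Write $\partial_f$ for the derivative with respect to $H$ in the direction $f\in\mathcal H$. For a vector field $U:\mathcal H\to\mathcal H$ define

$$
\delta U=(H,U)-\frac1N\sum_\alpha\partial_{e_\alpha}(e_\alpha,U). \tag{4}
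$$

In our application the first term will be the error of naive mean field theory, and the second the Onsager reaction term.

**Lemma 1.** *Let $U$ and a real function $Z$ be smooth on $\{\|H\|\le2L\}$. Suppose that on this set*

$$
\|U\|\le a,\qquad |Z|\le b,\qquad|\partial_fZ|\le b\|f\|,\qquad|Z-\delta U|\le\rho .
$$

*Then for every $u>0$,*

$$
\mathbb P\Big(\|H\|\le L,\ |Z|>\rho+\frac aN+2u\sqrt{\frac{ab}N}\Big)\le2e^{-u^2}.
$$

*Proof.* Let $\chi=\min\{1,(2-\|H\|/L)_+\}$, and put $\tilde Z=\chi Z$ and $\tilde U=\chi U$. The function $\tilde Z$ is bounded and $2b$-Lipschitz for $\|\cdot\|$. Since $\delta\tilde U=\chi\,\delta U-N^{-1}\partial_U\chi$ almost everywhere, we have $|\tilde Z-\delta\tilde U|\le\rho':=\rho+a/N$.

For $\theta\ge0$, Gaussian integration by parts gives

$$
\mathbb E\big[\delta\tilde U\,e^{\theta\tilde Z}\big]=\frac\theta N\,\mathbb E\big[\partial_{\tilde U}\tilde Z\,e^{\theta\tilde Z}\big]\le\frac{2\theta ab}N\,\mathbb E e^{\theta\tilde Z}.
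$$

Hence the derivative of $\log\mathbb Ee^{\theta\tilde Z}$ is at most $\rho'+2\theta ab/N$. Therefore $\log\mathbb Ee^{\theta\tilde Z}\le\theta\rho'+\theta^2ab/N$. Apply Chernoff's bound to $\tilde Z$, and repeat for $-\tilde Z$. ∎

If $a,\rho=O(1/N)$ and $b=O(1)$, a deviation of order $N^{-1/2}$ has probability exponentially small in $N$. This will be enough to compensate for the entropy of the initial conditions and fields.

## II. Dynamical TAP approach

### A. Formalism

Let $W$ be $\sqrt{2/N}$ times a standard Brownian motion in $\mathbb R^N$. Let $h:[0,T]\to\mathbb R^N$ be measurable with $|h(t)|\le K$, where $K>0$. In spin units, this bounds the mean square field per spin by $K^2$. The Langevin dynamics on the sphere is the Itô equation

$$
dX_t=\Big(\nabla H(X_t)+h(t)-\Lambda_tX_t+\frac{X_t}N\Big)dt+(I-X_tX_t^{\mathsf T})\,dW_t,\qquad X_0=x_0, \tag{5}
$$

where $\Lambda_t=1+X_t\cdot(\nabla H(X_t)+h(t))$.

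Brackets denote the average over $W$ alone, and $L^r$ norms refer to this average. We write $\operatorname{tr}=N^{-1}\operatorname{Tr}$. Let $Y(t,s)$ be the matrix $\delta X_t/\delta h(s)$, whose equation is given in Appendix A. The observables are

$$
\begin{gathered}
m(t)=\langle X_t\rangle,\qquad E(t)=\langle H(X_t)\rangle,\qquad\lambda(t)=\langle\Lambda_t\rangle,\\
C(t,s)=\langle X_t\cdot X_s\rangle,\qquad Q(t,s)=m(t)\cdot m(s),\qquad R(t,s)=\langle\operatorname{tr}Y(t,s)\rangle .
\end{gathered}
$$

From now on $c$ denotes constants that depend only on $\xi,K,A$. The notations $a\lesssim b$ and $a=O(b)$ mean $|a|\le e^{c(1+T)}b$.

### B. Dynamical TAP equations

For a function $\phi$, put $[\phi](t,u)=\phi(C(t,u))-\phi(Q(t,u))$. For $0\le s\le t$, define the reaction terms

$$
\begin{aligned}
\Omega_E(t)&=\int_0^tR(t,u)\,[\xi'](t,u)\,du,\\
\Omega_m(t)&=\int_0^tR(t,u)\,[\xi''](t,u)\,m(u)\,du,\\
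\Omega_C(t,s)&=\int_0^sR(s,u)\,[\xi'](t,u)\,du\\
&\quad+\int_0^tR(t,u)\big\{\xi''(C(t,u))C(u,s)-\xi''(Q(t,u))Q(u,s)\big\}\,du,\\
\Omega_R(t,s)&=\int_s^tR(t,u)\,\xi''(C(t,u))\,R(u,s)\,du .
\end{aligned}\tag{6}
$$

The dynamical TAP equations are

$$
\begin{aligned}
\dot m(t)&=\nabla H(m(t))+h(t)-\lambda(t)m(t)+\Omega_m(t),\\
\partial_tC(t,s)&=m(s)\cdot\big(\nabla H(m(t))+h(t)\big)-\lambda(t)C(t,s)+\Omega_C(t,s),\\
\partial_tR(t,s)&=-\lambda(t)R(t,s)+\Omega_R(t,s),\\
\lambda(t)&=1+m(t)\cdot\big(\nabla H(m(t))+h(t)\big)+\Omega_C(t,t),\\
E(t)&=H(m(t))+\Omega_E(t).
\end{aligned}\tag{7}
$$

Here $C$ is symmetric, $m(0)=x_0$ and $C(s,s)=R(s,s)=1$. Time derivatives are understood almost everywhere.

To recover the form in [3], subtract $m(s)$ times the first equation from the second, and $m(t)$ times the first from the fourth.

**Theorem 1.** *Let $T>0$. With probability at least $1-e^{-AN}$ over the couplings, $\|H\|\le L$ and the following holds for all $x_0$ on the sphere and all $h$ with $\sup_t|h(t)|\le K$.*

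*The observables of the dynamics (5) satisfy each equation in (7), for $0\le s\le t\le T$, with an error of norm at most*

$$
e^{c(1+T)}N^{-1/2}.
$$

*The boundary conditions hold exactly, except that $R(s,s)=1-1/N$.*

Both $x_0$ and $h$ may depend on the couplings in any way. Since $c$ does not depend on $T$, the error still tends to zero when $T$ is a small multiple of $\log N$. The rest of this section proves the theorem.

### C. Dynamics with a prescribed multiplier

We first study a process with additive noise. Fix a smooth $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,4]$ and $0$ on $[9,\infty)$. Put $F(x)=\psi(|x|^2)\nabla H(x)$. By (2) there is $L_1\le c$ such that $|\Lambda_t|\le L_1$ whenever $\|H\|\le L$.

Let $\mathcal K$ be the convex set of $K$-Lipschitz paths $k$ with $|k(0)|\le1$, with the supremum norm. For $k\in\mathcal K$ and a measurable function $\lambda$ with $|\lambda|\le L_1$, consider

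$$
x_t=\omega_t+\int_0^t\big(F(x_u)-\lambda(u)x_u\big)\,du,\qquad\omega=k+W. \tag{8}
$$

The path $k$ encodes both the initial condition and the field. Let $M(t,s)$ solve

$$
\partial_tM=(\nabla F(x_t)-\lambda(t))M,\qquad M(s,s)=I.
$$

In subsections C, D and E, the symbols $m,C,Q$ refer to (8), and $R=\langle\operatorname{tr}M\rangle$. We write $m_t=m(t)$ and $\psi_u=\psi(|x_u|^2)$. The terms (6) with $du$ replaced by $\langle\psi_u\rangle\,du$ are denoted by $\Omega^\psi$.

Suppose $\|H\|\le2L$. The field $F$ is linear in $H$ and has bounded derivatives, so $(\omega,H)\mapsto(x,M)$ is smooth. Each derivative solves a linear equation with matrix $\nabla F-\lambda$. Its source is a bounded multilinear expression in the variations and in lower derivatives. Gronwall's inequality gives

$$
|x_t|\lesssim1+\|\omega\|_\infty,\qquad\|M\|_{\rm op}\lesssim1.
$$

It also bounds the first two derivatives of $x_t$ and $M$ in $(\omega,H)$ by $O(1)$, for the norms $\|\omega\|_\infty$ and $\|H\|$. Explicitly,

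$$
\begin{aligned}
\partial_fx_t&=\int_0^t\psi_uM(t,u)\nabla f(x_u)\,du,\\
\partial_fM(t,s)&=\int_s^tM(t,u)\Big\{\psi_u\nabla^2f(x_u)+2\psi'(|x_u|^2)\nabla f(x_u)x_u^{\mathsf T}\\
&\hspace{8em}+D^2F(x_u)[\partial_fx_u,\cdot\,]\Big\}M(u,s)\,du .
\end{aligned}\tag{9}
$$

Call a real function of $(\omega,H)$ *regular* if it and its first two derivatives are $\lesssim(1+\|\omega\|_\infty)^c$. Products of regular functions are regular. For $|z|\lesssim1$, the following are regular:

$$
z\cdot x_t,\quad x_t\cdot x_u,\quad\psi_u,\quad z\cdot Mz,\quad\operatorname{tr}M.
$$

By (2), so are $H(x_t)$, $z\cdot\nabla H(x_t)$, $x_s\cdot\nabla H(x_t)$ and $\operatorname{tr}(\nabla^2H(x_t)M)$.

**Lemma 2.** *A regular function has thermal variance $\lesssim1/N$. If $G=(G_1,\dots,G_n)$ has regular components and $\phi$ is a fixed polynomial, then*

$$
\langle\phi(G)\rangle-\phi(\langle G\rangle)
$$

*and its derivative with respect to $k$ are $\lesssim1/N$.*

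*Proof.* The Gaussian Poincaré inequality gives $\operatorname{Var}G_i\le(2T/N)\langle\|D_\omega G_i\|^2\rangle$. By Doob's inequality, every fixed moment of $\|\omega\|_\infty$ is $O(1)$. This proves the variance bound, and so $\operatorname{Cov}(G_1,G_2)\lesssim1/N$.

The derivative of this covariance in a direction $\eta$ is

$$
\operatorname{Cov}(D_\omega G_1[\eta],G_2)+\operatorname{Cov}(G_1,D_\omega G_2[\eta]).
$$

The same inequality bounds it by $O(\|\eta\|_\infty/N)$. For a monomial, use

$$
\langle G_1\cdots G_n\rangle-\prod_i\langle G_i\rangle=\sum_{j=1}^{n-1}\operatorname{Cov}(G_1\cdots G_j,G_{j+1})\prod_{i>j+1}\langle G_i\rangle .\qquad\blacksquare
$$

For a unit vector $v$ and $s\le t$, define four linear forms on $\mathcal H$:

$$
\begin{aligned}
\ell_E(f)&=\langle f(x_t)\rangle-f(m_t),\\
\ell_m(f)&=\langle v\cdot\nabla f(x_t)\rangle-v\cdot\nabla f(m_t),\\
\ell_C(f)&=\langle x_s\cdot\nabla f(x_t)\rangle-m_s\cdot\nabla f(m_t),\\
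\ell_R(f)&=\langle\operatorname{tr}(\nabla^2f(x_t)M(t,s))\rangle .
\end{aligned}
$$

They depend on $H$ through the trajectory. The corresponding residuals are

$$
\begin{aligned}
Z_E&=\ell_E(H)-\Omega_E^\psi,&Z_m&=\ell_m(H)-v\cdot\Omega_m^\psi,\\
Z_C&=\ell_C(H)-\Omega_C^\psi,&Z_R&=\ell_R(H)-\Omega_R^\psi.
\end{aligned}
$$

**Proposition 3.** *With probability at least $1-e^{-AN}$, $\|H\|\le L$ and the four residuals are $\lesssim N^{-1/2}$, simultaneously for all $k,\lambda,v,s,t$.*

### D. The reaction terms

To each form $\ell$ associate $U=\sum_\alpha\ell(e_\alpha)e_\alpha$. By (1), $U(z)$ is the value of $\ell$ on the polynomial $x\mapsto\xi(x\cdot z)$. By (4),

$$
\delta U=\ell(H)-\frac1N\sum_\alpha(\partial_{e_\alpha}\ell)(e_\alpha). \tag{10}
$$

In the last term, the derivative acts only on the trajectory.

**Lemma 4.** *Fix $\lambda,v,s,t$. For $\|H\|\le2L$ and $k\in\mathcal K$, each of the four pairs $(Z,U)$ satisfies:*

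- *(a) $Z$ and its first two derivatives in $(k,H)$ are $\lesssim1$;*
- *(b) $\|U\|\lesssim1/N$ and $\|D_kU[\eta]\|\lesssim\|\eta\|_\infty/N$;*
- *(c) $|Z-\delta U|\lesssim1/N$.*

*Proof.* Part (a) follows from regularity, from (2) and from the bounds on $m_t$ and its derivatives.

For (b), let $|z|\le1$. The four vector fields are

$$
\begin{aligned}
U_E(z)&=\langle\xi(z\cdot x_t)\rangle-\xi(z\cdot m_t),\\
U_m(z)&=(z\cdot v)\{\langle\xi'(z\cdot x_t)\rangle-\xi'(z\cdot m_t)\},\\
U_C(z)&=\langle(z\cdot x_s)\xi'(z\cdot x_t)\rangle-(z\cdot m_s)\xi'(z\cdot m_t),\\
U_R(z)&=N^{-1}\langle\xi''(z\cdot x_t)\,z\cdot M(t,s)z\rangle .
\end{aligned}
$$

Lemma 2 applies to the first three. The last is $N^{-1}$ times the average of a regular function.

For (c), we compute the sum in (10). Differentiating (1) gives

$$
\begin{aligned}
\sum_\alpha\partial_ie_\alpha(x)\,\partial_ke_\alpha(y)&=\xi'\delta_{ik}+\xi''y_ix_k,\\
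\sum_\alpha\partial_{ij}e_\alpha(x)\,\partial_ke_\alpha(y)&=\xi''(\delta_{ik}y_j+\delta_{jk}y_i)+\xi'''y_iy_jx_k,\\
\sum_\alpha\partial_{ij}e_\alpha(x)\,\partial_{kl}e_\alpha(y)&=\xi''(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})+\cdots .
\end{aligned}
$$

The argument of $\xi$ is $x\cdot y$, and the dots stand for terms with at most one Kronecker symbol.

When contracted with a multilinear form of bounded norm, a term with no Kronecker symbol is $O(1)$. A term with one Kronecker symbol is $O(N)$. Therefore, for matrices $B,B'$ and a vector $a$,

$$
\begin{aligned}
\frac1N\sum_\alpha\nabla e_\alpha(x)\cdot B\nabla e_\alpha(y)&=\xi'\operatorname{tr}B+O(1/N),\\
\frac1N\sum_\alpha a\cdot\nabla^2e_\alpha(x)B\nabla e_\alpha(y)&=\xi''\,(a\cdot y)\operatorname{tr}B+O(1/N),\\
\frac1N\sum_\alpha\operatorname{tr}\big(\nabla^2e_\alpha(x)B\nabla^2e_\alpha(y)B'\big)&=\xi''\operatorname{tr}B\operatorname{tr}B'+O(1/N).
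\end{aligned}\tag{11}
$$

In the last line, the second double pairing contributes $N^{-2}\xi''\operatorname{Tr}(B^{\mathsf T}B')=O(1/N)$. All errors are polynomially bounded in $|x|,|y|,|a|$ and the operator norms, so they can be averaged over $W$.

*Energy.* We have $(\partial_f\ell_E)(f)=\langle(\nabla f(x_t)-\nabla f(m_t))\cdot\partial_fx_t\rangle$. By (9) and (11), the normalised sum in (10) equals

$$
\int_0^t\big\langle\psi_u\operatorname{tr}M(t,u)\,\{\xi'(x_t\cdot x_u)-\xi'(m_t\cdot x_u)\}\big\rangle\,du+O(1/N).
$$

Apply Lemma 2, treating $m_t$ as a fixed vector. Since $\langle m_t\cdot x_u\rangle=Q(t,u)$, the result is $\Omega_E^\psi+O(1/N)$.

*Magnetisation and correlation.* Let $a=v$ or $a=x_s$, respectively. Then

$$
\begin{aligned}
(\partial_f\ell)(f)&=\big\langle\big(\nabla^2f(x_t)a-\nabla^2f(m_t)\langle a\rangle\big)\cdot\partial_fx_t\big\rangle\\
&\quad+\big\langle(\nabla f(x_t)-\nabla f(m_t))\cdot\partial_fa\big\rangle .
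\end{aligned}
$$

Up to $O(1/N)$, the first line contributes

$$
\int_0^t\big\langle\psi_u\operatorname{tr}M(t,u)\{\xi''(x_t\cdot x_u)\,a\cdot x_u-\xi''(m_t\cdot x_u)\,\langle a\rangle\cdot x_u\}\big\rangle\,du .
$$

The second line vanishes for $a=v$. For $a=x_s$ it contributes, up to $O(1/N)$,

$$
\int_0^s\big\langle\psi_u\operatorname{tr}M(s,u)\{\xi'(x_t\cdot x_u)-\xi'(m_t\cdot x_u)\}\big\rangle\,du .
$$

Lemma 2 turns these expressions into $v\cdot\Omega_m^\psi$ and $\Omega_C^\psi$, up to $O(1/N)$.

*Response.* Here

$$
(\partial_f\ell_R)(f)=\big\langle\operatorname{tr}\big(D^3f(x_t)[\partial_fx_t]\,M(t,s)\big)+\operatorname{tr}\big(\nabla^2f(x_t)\,\partial_fM(t,s)\big)\big\rangle .
$$

Insert (9). In every term except the one containing $\nabla^2f(x_u)$, the second copy of $f$ is differentiated only once. The sum over $\alpha$ then produces at most one Kronecker symbol, contracted with a bounded multilinear form. The prefactor is $N^{-2}$, so these terms are $O(1/N)$.

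By the last line of (11), the remaining term gives

$$
\int_s^t\big\langle\psi_u\,\xi''(x_t\cdot x_u)\operatorname{tr}M(t,u)\operatorname{tr}M(u,s)\big\rangle\,du+O(1/N).
$$

By Lemma 2, this is $\Omega_R^\psi+O(1/N)$. ∎

### E. Uniformity in the initial condition and the field

We now prove Proposition 3. First restrict the parameters other than $k$ to finite sets:

- $v$ belongs to a $1/2$-net of the sphere with at most $5^N$ points;
- $s$ and $t$ belong to a grid of mesh at most $1/N$;
- $\lambda$ equals $L_1$ or $-L_1$ on each of $N$ equal subintervals of $[0,T]$.

The logarithm of the number of choices is $\lesssim N$.

For $k$ we use chaining [13]. The set $\mathcal K$ has $2^{-j}$-nets $\mathcal K_j\subset\mathcal K$ with

$$
\log|\mathcal K_j|\lesssim N2^j(j+1).
$$

To see this, sample a path at $O(2^j)$ times and round each value to a net of the ball of radius $1+KT$.

Choose $J$ with $N\le2^J<2N$. Apply Lemma 1 to $Z_k$ for $k\in\mathcal K_0$. For $1\le j\le J$, apply it also to all differences $Z_k-Z_{k'}$ with $k\in\mathcal K_j$, $k'\in\mathcal K_{j-1}$ and $\|k-k'\|_\infty\le3\cdot2^{-j}$, using the vector field $U_k-U_{k'}$. By Lemma 4 and the convexity of $\mathcal K$, at level $j$ we may take

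$$
a\lesssim2^{-j}/N,\qquad b\lesssim2^{-j},\qquad\rho\lesssim1/N.
$$

Take $u^2=BN2^j(j+1)$. For a sufficiently large $B\lesssim1$, the failure probabilities sum to at most $\frac12e^{-AN}$ over all levels and all parameters. Together with (3), this defines the event of the proposition.

On this event, approximate any $k\in\mathcal K$ successively by points of $\mathcal K_0,\dots,\mathcal K_J$. Using Lemma 4(a) for the final step, we obtain

$$
|Z_k|\lesssim2^{-J}+\sum_{j=0}^J\Big(\frac1N+\frac{2^{-j/2}\sqrt{j+1}}{\sqrt N}\Big)\lesssim N^{-1/2}.
$$

It remains to remove the restrictions. The residual $Z_m$ is linear in $v$, so passing to all unit vectors costs a factor $2$.

For each fixed $r$ we have $\|x_t-x_{t'}\|_{L^r}\lesssim|t-t'|^{1/2}$, and $M$ is Lipschitz in both times. Thus the residuals are Hölder-$1/2$ in $(s,t)$ with constant $O(1)$. Leaving the time grid costs $O(N^{-1/2})$.

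Finally, Appendix B shows that passing to an arbitrary $\lambda$ costs $O(1/N)$. This proves Proposition 3. ∎

### F. Return to the sphere

Work on the event of Proposition 3 and take any $x_0$ and $h$. In (8), use the same noise as in (5) and set

$$
k(t)=x_0+\int_0^th(u)\,du,\qquad\lambda(t)=\langle\Lambda_t\rangle .
$$

These choices depend on the couplings, which Proposition 3 allows. Appendix A proves that

$$
\|X_t-x_t\|_{L^2}+\|\Lambda_t-\lambda(t)\|_{L^2}\lesssim N^{-1/2},\qquad\big\langle|Y(t,s)-M(t,s)|_{\rm HS}^2\big\rangle\lesssim1. \tag{12}
$$

We use (12) together with (2) and the inequality $|\operatorname{tr}(BB')|\le N^{-1/2}\|B\|_{\rm op}|B'|_{\rm HS}$. It follows that $m,C,R$ and all the averages appearing in the four forms $\ell(H)$ differ by $O(N^{-1/2})$ between the two processes. Moreover,

$$
1-\langle\psi_u\rangle\le\langle|X_u-x_u|^2\rangle\lesssim1/N.
$$

Thus the four estimates of Proposition 3 hold for the spherical process, with the terms (6) themselves.

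Now average (5), its scalar product with $X_s$, and the trace of equation (A1) for $Y$. By (12),

$$
\begin{aligned}
\dot m(t)&=\langle\nabla H(X_t)\rangle+h(t)-\lambda(t)m(t)+O(N^{-1/2}),\\
\partial_tC(t,s)&=\langle X_s\cdot\nabla H(X_t)\rangle+m(s)\cdot h(t)-\lambda(t)C(t,s)+O(N^{-1/2}),\\
\partial_tR(t,s)&=\langle\operatorname{tr}(\nabla^2H(X_t)Y(t,s))\rangle-\lambda(t)R(t,s)+O(N^{-1/2}).
\end{aligned}
$$

By definition, $\lambda(t)=1+\langle X_t\cdot\nabla H(X_t)\rangle+m(t)\cdot h(t)$ and $E(t)=\langle H(X_t)\rangle$. Substituting the four estimates gives (7) with the stated error. This proves Theorem 1. ∎

## III. Analysis of the closed equations

In this section $T$ is fixed, and $\kappa$ denotes constants depending only on $\xi,K,A,T$.

### A. The solution

Theorem 1 says that the true observables nearly solve (7). We now show that they are close to its exact solution.

**Theorem 2.** *On the event of Theorem 1, for $N\ge N_0(\xi,K,A,T)$ and all admissible $x_0,h$, the system (7) has a unique bounded solution $(\bar m,\bar C,\bar R,\bar\lambda,\bar E)$ on $[0,T]$. It satisfies*

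$$
\sup_{0\le s\le t\le T}\big(|m-\bar m|+|C-\bar C|+|R-\bar R|+|\lambda-\bar\lambda|+|E-\bar E|\big)\le\kappa N^{-1/2}. \tag{13}
$$

*It also describes a single run: for all $s,t$ and all unit vectors $v$,*

$$
\|X_t\cdot X_s-\bar C(t,s)\|_{L^2}+\|H(X_t)-\bar E(t)\|_{L^2}+\|v\cdot(X_t-\bar m(t))\|_{L^2}\le\kappa N^{-1/2}.
$$

*Proof.* Eliminate $\lambda$ using the fourth equation of (7). Integrate the first three equations from their boundary values. This gives a fixed point equation $y=\mathcal Ty$ for $y=(m,C,R)$, in the space of bounded Borel functions.

Let $\|y\|_t$ be the supremum norm over times at most $t$. The integrands at time $u$ are polynomial in $y$ and involve only times at most $u$. By (2), on a ball of given radius,

$$
\|\mathcal Ty-\mathcal Ty'\|_t\le\kappa_1\int_0^t\|y-y'\|_u\,du, \tag{14}
$$

with $\kappa_1$ independent of $N$.

The true observables $y^0$ are bounded independently of $N$. Take the ball of radius $\|y^0\|_T+1$. Theorem 1 gives $\|\mathcal Ty^0-y^0\|_T\le\varepsilon:=\kappa N^{-1/2}$. As long as they stay in the ball, the iterates $y^{n+1}=\mathcal Ty^n$ satisfy

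$$
\|y^{n+1}-y^n\|_T\le\varepsilon\,(\kappa_1T)^n/n! .
$$

For large $N$ we have $\varepsilon e^{\kappa_1T}\le1$, so they never leave it. They converge to a fixed point within $\varepsilon e^{\kappa_1T}$ of $y^0$. Uniqueness follows from (14) and Gronwall's inequality.

The last two equations of (7) give the bounds on $\lambda$ and $E$. The single-run estimate follows from (12), (13) and the variance bound in Lemma 2. ∎

### B. Optimality of the error

Let $r(t)$ be the left side minus the right side of the first equation in (7), evaluated on the true observables.

**Theorem 3.** *Suppose $\gamma_3\ne0$, and fix $x_0$ and $T>0$. There is $c_0>0$, independent of $N$ and $x_0$, with the following property. For large $N$, with probability at least $1-3e^{-N}$, there is a constant field with $|h|\le K$ for which*

$$
\Big|\int_0^Tr(t)\,dt\Big|\ge c_0N^{-1/2}.
$$

*Consequently, the order $N^{-1/2}$ is optimal both in Theorem 1 and in (13).*

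*Proof.* Consider the polynomials $f_w(x)=(w\cdot x)|x|^2$. Expanding in the basis $e_\alpha$ gives

$$
(f_w,f_w)=\frac{(N+2)|w|^2}{3\gamma_3^2}.
$$

Orthogonal projection onto this subspace decomposes the Hamiltonian as $H=H'+f_w$. Here $w$ is independent of $H'$ and is a centred Gaussian vector with covariance $\sigma^2I$, where $\sigma^2=3\gamma_3^2/(N(N+2))$.

Choose $h=-w$. On the sphere, this field cancels the tangential force due to $f_w$. Hence $X,m,C,R$ are those of the Hamiltonian $H'$ in zero field, and do not depend on $w$.

Mark the quantities of that system with a prime, and put $q=|m|^2$. Then

$$
\lambda=\lambda'+2w\cdot m,\qquad\nabla f_w(m)=qw+2(w\cdot m)m .
$$

Substituting gives the exact identity

$$
r(t)=r'(t)+(1-q(t))\,w. \tag{15}
$$

For large $N$, outside probability $2e^{-N}$, we have $\|H\|\le L$ and $|w|\le\min(K,1)$. In particular $\|H'\|\le L+1$. For such $H'$, equation (5) gives

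$$
\sqrt{1-q(t)}=\|X_t-m(t)\|_{L^2}\ge\sqrt{2t}-ct-\sqrt{2t/N}.
$$

Thus $\theta:=\int_0^T(1-q)\,dt$ is bounded below by a positive constant.

Conditionally on $H'$, the integral of (15) is Gaussian with covariance $\theta^2\sigma^2I$. Bound its density by its maximum. The probability of any ball of radius $\epsilon\theta\sigma\sqrt N$ is then at most $(\epsilon\sqrt e)^N$. Taking $\epsilon=e^{-3/2}$ proves the lower bound.

Finally, $\int_0^Tr\,dt$ is a Lipschitz function of $(m,C,R,\lambda)$ on bounded sets, and it vanishes on the exact solution. So the left side of (13) is also bounded below by a constant times $N^{-1/2}$. ∎

The obstruction comes from the partial trace of the cubic coupling tensor. Theorem 3 concerns the equations (7) and does not exclude more accurate equations with additional terms.

### C. Late times and the susceptibility

Uniformity in $x_0$ allows us to restart the dynamics. Let the field be defined and bounded by $K$ for all times. Let $\tau$ be any finite stopping time, which may depend on the couplings and may be exponentially large in $N$. By the strong Markov property, conditionally on the past up to $\tau$, Theorems 1 and 2 describe the window $[\tau,\tau+T]$ with $x_0=X_\tau$. The event and the constants are unchanged.

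Likewise, the theorems apply conditionally on a starting point drawn from any Gibbs measure, whatever its pattern of replica symmetry breaking. In this generality the description needs the $N$-dimensional equation for $m$, whereas the special initial conditions of [5–7] admit scalar equations.

Uniformity in $h$ gives control of the whole susceptibility operator, in addition to its trace $R$.

**Corollary 4.** *In the setting of Theorem 2, for every $\epsilon>0$ and all $h,\eta$ with supremum norm at most $K/2$,*

$$
\sup_{t\le T}\big|D_hm(t)[\eta]-D_h\bar m(t)[\eta]\big|\le\kappa_\epsilon N^{-1/2+\epsilon}.
$$

*Proof.* Fix $t$ and a unit vector $v$. For $|\theta|\le1$, let $\phi(\theta)=v\cdot(m(t)-\bar m(t))$, computed in the field $h+\theta\eta$. By (13), $|\phi|\le\kappa N^{-1/2}$.

Every derivative of $\phi$ is bounded independently of $N$. For $\bar m$ this follows from the implicit function theorem: $\mathcal T$ is polynomial, and (14) bounds $(I-D\mathcal T)^{-1}$.

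For $m$, differentiate (5) in $\theta$. Each derivative solves a linear stochastic equation whose sources are multilinear in lower derivatives. The derivatives of the drift are bounded in operator norm. Those of the noise coefficient, including the factor $\sqrt{2/N}$, are bounded in Hilbert–Schmidt norm. Induction with Itô's formula and Gronwall's inequality therefore bounds all moments.

Taylor's formula now gives, for every $n\ge2$ and $0<\rho\le1$,

$$
|\phi'(0)|\le\kappa_n\big(N^{-1/2}\rho^{-1}+\rho^{n-1}\big).
$$

Take $\rho=N^{-1/(2n)}$ with $n\ge1/(2\epsilon)$. ∎

## IV. Conclusion

For almost every sample of a mixed spherical spin glass, in the quantitative sense of Theorem 1, the dynamical TAP equations hold from every point of the sphere. On any bounded time window, the thermal averages are determined to order $N^{-1/2}$ by one deterministic curve $\bar m(t)$ and two scalar memory functions. The couplings enter only through $H$ and $\nabla H$ along that curve. This confirms the claim of [3] that the initial condition may be correlated with the couplings, and it gives the sharp size of the error.

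Our constants grow with the length of the window. We therefore do not prove the asymptotic ageing scenario discussed in [3]. Nor do we treat the non-causal solutions associated with barrier crossing. Theorem 2 reduces the first of these questions, with $N\to\infty$ taken before $t\to\infty$, to the study of the deterministic system (7).

## Appendix A: The spherical constraint

We prove (12). Put $\Lambda(y,t)=1+y\cdot(F(y)+h(t))$. This function is $c$-Lipschitz in $y$, and $\Lambda_t=\Lambda(X_t,t)$. Let $D_t=X_t-x_t$.

By Lemma 2, $\Lambda(x_t,t)$ has variance $\lesssim1/N$. Since $\lambda(t)$ is the mean of $\Lambda_t$,

$$
\|\Lambda_t-\lambda(t)\|_{L^2}\le c\|D_t\|_{L^2}+O(N^{-1/2}).
$$

Subtracting (8) from (5) gives

$$
dD_t=\Big(F(X_t)-F(x_t)-\lambda D_t-(\Lambda_t-\lambda)X_t+\frac{X_t}N\Big)dt-X_t(X_t\cdot dW_t).
$$

The martingale has quadratic variation $2\,dt/N$. Itô's formula yields

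$$
\frac d{dt}\langle|D_t|^2\rangle\le c\langle|D_t|^2\rangle+O(1/N).
$$

Since $D_0=0$, the first part of (12) follows.

The response matrix starts from $Y(s,s)=I-X_sX_s^{\mathsf T}$ and solves the linearised equation

$$
\begin{aligned}
dY&=\mathcal A_tY\,dt-(X_t\cdot dW_t)Y-X_t\,dW_t^{\mathsf T}Y,\\
\mathcal A_t&=\nabla F(X_t)-\Lambda_tI+I/N-X_t\nabla\Lambda(X_t,t)^{\mathsf T}.
\end{aligned}\tag{A1}
$$

Here $\|\mathcal A_t\|_{\rm op}\le c$, and $\nabla F=\nabla^2H$ on the sphere.

Put $\Delta=Y-M$, so that $|\Delta(s,s)|_{\rm HS}=1$. Its drift is

$$
\mathcal A_t\Delta+(\mathcal A_t-\nabla F(x_t)+\lambda I)M.
$$

The last term of $\mathcal A_t$ has rank one. Therefore the second summand has Hilbert–Schmidt norm

$$
\lesssim1+\sqrt N\big(|D_t|+|\Lambda_t-\lambda(t)|\big),
$$

which is $O(1)$ in $L^2$.

The quadratic variation of the martingale in (A1) has rate at most

$$
\frac cN|Y|_{\rm HS}^2\le c|\Delta|_{\rm HS}^2+O(1).
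$$

Hence $\frac d{dt}\langle|\Delta|_{\rm HS}^2\rangle\le c\langle|\Delta|_{\rm HS}^2\rangle+O(1)$. Gronwall's inequality gives the second part of (12).

## Appendix B: Arbitrary multipliers

Let $\lambda$ be measurable with $|\lambda|\le L_1$. We construct $\lambda'$ with values $\pm L_1$ on the $N$ equal subintervals of $[0,T]$.

Set $\Theta(t)=\int_0^t(\lambda-\lambda')\,du$. On each subinterval, take $\lambda'=L_1$ if $\Theta\ge0$ at its left endpoint, and $\lambda'=-L_1$ otherwise. By induction,

$$
\sup_t|\Theta(t)|\le2L_1T/N .
$$

Let $x$ and $x'$ solve (8) with multipliers $\lambda$ and $\lambda'$. The process $x$ also solves (8) with multiplier $\lambda'$, provided that we subtract from $\omega_t$ the path

$$
\int_0^t(\lambda-\lambda')x_u\,du=\Theta(t)x_t-\int_0^t\Theta(u)\,dx_u .
$$

By the Burkholder–Davis–Gundy inequality, the supremum of this path is $O(1/N)$ in each fixed $L^r$. The solution is Lipschitz in $\omega$, so the same bound holds for $\|x-x'\|_\infty$.

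Finally, $M(t,s)$ is $\exp(-\int_s^t\lambda)$ times the propagator of $\nabla F(x_u)$. Therefore

$$
\|M-M'\|_{\rm op}\lesssim N^{-1}+\|x-x'\|_\infty .
$$

The residuals depend on $\lambda$ only through $x$ and $M$. By (2) and Hölder's inequality, each of them changes by $O(1/N)$.

## References

[1] A. Crisanti, H. Horner and H.-J. Sommers, *Z. Phys. B* **92**, 257 (1993); L. F. Cugliandolo and J. Kurchan, *Phys. Rev. Lett.* **71**, 173 (1993).

[2] D. J. Thouless, P. W. Anderson and R. G. Palmer, *Phil. Mag.* **35**, 593 (1977).

[3] G. Biroli, *Dynamical TAP approach to mean field glassy systems*, arXiv:cond-mat/9909415.

[4] Y. Roudi and J. Hertz, *Dynamical TAP equations for non-equilibrium Ising spin glasses*, arXiv:1103.1044; B. Bravi, P. Sollich and M. Opper, *Extended Plefka expansion for stochastic dynamics*, arXiv:1509.07066.

[5] G. Ben Arous, A. Dembo and A. Guionnet, *Probab. Theory Relat. Fields* **136**, 619 (2006).

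[6] A. Dembo and E. Subag, *Dynamics for spherical spin glasses: disorder dependent initial conditions*, arXiv:1908.01126.

[7] A. Dembo and E. Subag, *Dynamics for spherical spin glasses: Gibbs distributed initial conditions*, arXiv:2503.23342.

[8] M. Arnese and K. Hu, *Quantitative propagation of chaos and universality for asymmetric Langevin spin glass dynamics*, arXiv:2604.05234; Y. Chen, G. Giapitzakis and Y. Shen, *Non-asymptotic dynamical mean field theory of Langevin algorithms in the spiked matrix model*, arXiv:2612.23526.

[9] G. Ben Arous, R. Gheissari and A. Jagannath, *Bounding flows for spherical spin glass dynamics*, arXiv:1808.00929; M. Sellke, *The threshold energy of low temperature Langevin dynamics for pure spherical spin glasses*, Comm. Pure Appl. Math. (2024).

[10] S. Chatterjee, *Probab. Theory Relat. Fields* **138**, 305 (2007); I. Nourdin and F. Viens, *Electron. J. Probab.* **14**, 2287 (2009).

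[11] S. Chatterjee, *Spin glasses and Stein's method*, arXiv:0706.3500.

[12] E. Subag, *Free energy landscapes in spherical spin glasses*, arXiv:1804.10576.

[13] R. M. Dudley, *J. Funct. Anal.* **1**, 290 (1967).
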